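# Critical Line of the Two-Dimensional Ising Model with Quenched Site Dilution: Expansion to All Orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the critical temperature of the square-lattice Ising model with quenched site dilution has an asymptotic expansion to all orders in the vacancy density. Although the disorder is marginal, the expansion contains only integer powers and no logarithms. Its coefficients follow from a recursion for the lattice fermion propagator. The proof uses neither replicas nor a continuum limit. At first order it establishes the predicted initial slope. At second order it gives the exact curvature of the critical line as an absolutely convergent sum over pairs of vacancies.

## 1. Introduction

When nonmagnetic atoms are substituted into a ferromagnet, the most visible effect is a lower Curie temperature. For the 2D Ising model with a fraction $p$ of magnetic sites, little is known exactly about the curve $T_c(p)$. Au-Yang, Fisher and Ferdinand [1] solved the model with regularly spaced vacancies and found the initial slope $1.5648$; see also [2]. Their higher terms refer to periodic arrays and contain logarithms. Plechko [3] wrote the randomly diluted model as a fermionic integral. Using replicas and a continuum approximation, to first order in $1-p$, he obtained the $N=0$ Gross–Neveu model known from bond disorder [4]. The vanishing of its mass gives the same slope. Recently Ben Alì Zinati, Gori and Codello [5] computed the whole curve numerically from random supercells.

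On the rigorous side, comparison inequalities give bounds on $T_c$ [6]. Recent work treats crossing estimates and scaling limits for bond disorder of small amplitude [7, 8]. A vacancy is a rare perturbation of order one, so it falls outside that setting. To our knowledge, even the initial slope has not been proved for random vacancies, and the curvature has not been obtained.

In this paper we prove that, with $x=1-p$ and for every $N$,
$$
\coth\beta_c(p)=s_0+s_1x+\dots+s_Nx^N+O(x^{N+1}),\qquad x\to0, \tag{1}
$$
where $s_0=1+\sqrt2$. We start from the fermionic action of [3] and expand its self-energy in the number of distinct vacancies. Repeated scattering within each group of vacancies is summed exactly. After mass renormalization, the expansion gives an approximate inverse of the random fermionic matrix on a torus whose side is any fixed power of $1/x$. A finite-size criterion then identifies the phase of the infinite system. The coefficients are defined in (15), and the first two are evaluated in (25) and (26).

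The self-consistent $T$-matrix comes from the theory of alloys [9]. Feeding a renormalized finite-order expansion into a finite-volume criterion is an idea used for Anderson localization by Spencer and Elgart [10].

## 2. The model

The spins $\sigma_v=\pm1$ occupy the square lattice, with
$$
-\beta H=\beta\sum_{\langle uv\rangle}y_uy_v\sigma_u\sigma_v . \tag{2}
$$
The $y_v\in\{0,1\}$ are independent with mean $p$. We write $\omega_v=1-y_v$, $s=\coth\beta$, and $\mathbb E$ for the disorder average. The critical point $\beta_c(p)$ is the infimum of the $\beta$ for which the magnetization $\mathbb E\langle\sigma_0\rangle^+$ is positive. This magnetization is nondecreasing in $\beta$. Distances $|r|$ are in the maximum norm, and $\langle r\rangle=1+|r|$.

Let $\phi_y$ be the Fortuin–Kasteleyn (FK) measure with edge parameters $y_uy_v(1-e^{-2\beta})$. We use the following standard facts [11]. The measure is positively associated and increasing in $y$. Given the edges outside a box, it lies between the free and wired measures $\phi^0,\phi^1$ of the box. Its planar dual is an FK measure, with free and wired conditions exchanged. The magnetization is the averaged wired probability that the origin lies in an infinite cluster.

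We also use Lieb's inequality [12]. For $\Lambda_\ell=[-\ell,\ell]^2$ and arbitrary edge parameters in $[0,1]$, it gives
$$
\phi^1_{\Lambda_\ell}(0\leftrightarrow\partial\Lambda_\ell)\le\sum_{z\in\partial\Lambda_\ell}\phi^0_{\Lambda_\ell}(0\leftrightarrow z). \tag{3}
$$

On the $L\times L$ torus, let $Q\{y\}$ be the sum over even subgraphs with edge weights $y_uy_v/s$. Let $Q_h$ be the part with homology class $h\in\mathbb Z_2^2$. A uniformly chosen even subgraph of the FK configuration has these weights [13]. Hence
$$
q_h:=Q_h/Q=\phi_y\big(\mathbf 1_{h\in\Gamma}/|\Gamma|\big), \tag{4}
$$
where $\Gamma\subset\mathbb Z_2^2$ is the group of classes of open even subgraphs.

## 3. Fermionization

Let $\mathsf e_0,\dots,\mathsf e_3$ be the unit lattice vectors in counterclockwise order, with $\mathsf e_0=(1,0)$. Let $\rho$ be the $4\times4$ matrix whose nonzero entries are $\rho_{01}=\rho_{12}=\rho_{23}=1$ and $\rho_{30}=-1$. On fields with four components per site, define
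$$
V=\rho+\rho^2+\rho^3,\qquad (K\psi)_a(v)=(\rho^2\psi)_a(v+\mathsf e_a),
$$
$$
D=V-sK,\qquad D_y=D-V_\omega,\qquad V_\omega=\bigoplus_v\omega_vV . \tag{5}
$$
These matrices are real and antisymmetric. The form $\frac12\psi^TD_y\psi$ is the four-component action of [3], in the variables $\psi=(a_{mn},b_{mn},-a^*_{m-1n}/s,-b^*_{mn-1}/s)$. The disorder enters linearly, and different sites act on different blocks.

For a short-range matrix $F$ on the torus, put $F^\theta_{uv}=e^{i\theta\cdot(u-v)/L}F_{uv}$, where $u-v$ is the shortest displacement. This twist respects products as long as the ranges add up to less than $L/2$.

We have $K^2=-1$, $\det K^\theta=1$ and $\rho^2V=-(1+\rho+\rho^{-1})$. Conjugating $s^{-1}KD_y$ by $\mathrm{diag}(e^{i\pi a/4})$ therefore gives the Kac–Ward matrix, with a factor $y_v$ for each visit to $v$. The Kac–Ward formula on the torus ([14], Section 2) states that
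$$
\det(D_y^\theta/s)=(Q-2Q_{h(\theta)})^2,\qquad\theta\in\{0,\pi\}^2, \tag{6}
$$
where $\theta\mapsto h(\theta)$ is a bijection onto $\mathbb Z_2^2$ with $h(0)=0$.

## 4. The self-energy (lattice)

Let $\Lambda$ be a finite set of sites and $g=(g_{uv})$ a matrix of arbitrary $4\times4$ blocks. It will play the role of the averaged propagator. For $Y\subset\Lambda$ put $\Delta_Y(g)=\det(1-Vg|_Y)$. With $g$ held fixed, we seek a formal series $\Sigma=\sum_{j\ge1}x^j\Sigma_j[g]$ such that
$$
W=V_\omega-\Sigma,\qquad \mathcal T=W+Wg\,\mathcal T,\qquad \mathbb E\,\mathcal T=0. \tag{7}
$$
At order $x^j$ of the last equation, $\Sigma_j$ appears only in the term $-\Sigma_j$ from the configuration without vacancies. So there is a unique solution. Expand
$$
\mathcal T=\sum_{S\subset\Lambda}\sum_{j\ge0}x^j\xi_S\,\mathcal T_{S,j},\qquad \xi_S=\prod_{v\in S}(\omega_v-x). \tag{8}
$$
By the recursion, $\Sigma_j$ and $\mathcal T_{S,j}$ are rational in $g$, and their denominators are products of the $\Delta_Y$.

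We next determine their Taylor series at $g=0$. To a word $w=(w_1,\dots,w_k)$ of sites, assign the matrix $A(w)=Vg_{w_1w_2}V\cdots g_{w_{k-1}w_k}V$, placed in the block $(w_1,w_k)$. For a partition $P$ of the positions $1,\dots,k$, let $\kappa_P(w)$ be the product, over its parts, of the joint cumulants of the $\omega_{w_i}$. It vanishes unless each part carries a single site, and it is divisible by $x^{|P|}$. Call a nonempty interval of positions *closed* if it is a union of parts. Then
$$
\Sigma=\sum_wA(w)\sum_{P:\ \text{no proper closed interval}}\kappa_P(w),
$$
$$
\mathbb E[\xi_S\mathcal T]=\sum_wA(w)\sum_{P:\ \text{no closed interval}}\kappa_P(w). \tag{9}
$$
In the second line, $P$ partitions the positions together with one extra element $\omega_v-x$ for each $v\in S$. The coefficient in the first line is Lehner's expression for a free cumulant [15].

To prove (9), insert the first line into $\mathcal T=W+WgW+\cdots$ and expand the moments in cumulants. For given $w$ and $P$, the insertions of $-\Sigma$ occupy an arbitrary family of minimal closed intervals, each with a sign $-1$. Distinct minimal closed intervals are disjoint, because a nonempty intersection of closed intervals is closed. The signs therefore cancel unless there is no closed interval, which gives the second line. For $S=\emptyset$ the whole interval is closed, so $\mathbb E\mathcal T=0$. Uniqueness now gives the first line.

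Denote by $\Sigma_j^X(u,v)$ and $\mathcal T_{S,j}^X(u,v)$ the contributions of the words from $u$ to $v$ whose set of sites is exactly $X$. The coefficients in (9) do not depend on $\Lambda$. These contributions are thus obtained by inclusion–exclusion from the solutions of (7) on subsets of $X$. They are again rational, with denominators built from $\Delta_Y$, $Y\subset X$.

Since $\mathbb E[\xi_S\mathcal T]=(x-x^2)^{|S|}\sum_jx^j\mathcal T_{S,j}$, formula (9) shows that $\Sigma_j^X$ requires $|X|\le j$. Likewise $\mathcal T^X_{S,j}$ requires $S\subset X$ and $|X|\le|S|+j$. Up to relabelling, only finitely many rational functions occur at each order.

To a monomial in the entries of $g$, associate a graph on $X$ with one edge $ab$ for each factor from $g_{ab}$. The graphs in the Taylor series are connected and have the following properties.

**(a)** For $\Sigma^X_j(u,v)$, after an edge $uv$ is added, every cut is crossed by at least four edges.

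**(b)** For $\mathcal T^X_{S,j}(u,v)$, every nonempty $Y\subset X\setminus\{u,v\}$ is left by at least two edges, and by at least four if $Y\cap S=\emptyset$.

Indeed, in both cases the number of crossings is even and positive. If it were two in (a), the sites on one side of the cut would fill a proper closed interval. If it were two in (b), with $Y\cap S=\emptyset$, the sites of $Y$ would fill a closed interval. Both are excluded by (9).

The numerator of each rational function is its Taylor series times its denominator. This multiplication only adds edges. Hence *every monomial of the numerator is connected and satisfies (a) or (b)*. The numerator is a finite sum, so we never need the multiple-scattering series to converge.

We can now apply power counting in the manner of Weinberg and Hepp [16]. Fix $n$ and $0<\delta\le1$. Suppose, on $\mathbb Z^2$ or on the torus, that
$$
|g_{ab}|\le C\langle a-b\rangle^{-1+\epsilon},\qquad |\Delta_Y(g)|\ge c>0\quad\text{for }|Y|\le n,
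$$
with $\epsilon$ small enough in terms of $n$ and $\delta$. We claim that, for $j\le n$,
$$
\sum_X|\Sigma_j^X(u,v)|\le C'\langle u-v\rangle^{-3+\delta}, \tag{10}
$$
and, on the torus,
$$
\sum_{|S|\le n-j}|\mathcal T_{S,j}(u,v)|^2\le C'L . \tag{11}
$$

Consider one graph with $E$ edges, and sum over the positions of its vertices with $u,v$ pinned. At scale $\nu=0,1,\dots$, form clusters by linking vertices at distance at most $2^\nu$. Let $E_\nu$ count the edges between different clusters, and $F_\nu$ the clusters with no pinned vertex. The monomial is at most $C\prod_\nu2^{-(1-\epsilon)E_\nu}$.

A given sequence of clusterings is realized by at most $C\prod_\nu4^{F_\nu}$ placements. To see this, order the vertices with the pinned ones first. If an unpinned vertex $i$ first shares a cluster with an earlier vertex at scale $\nu_i$, it has at most $C4^{\nu_i}$ positions, and $\sum_i\nu_i=\sum_\nu F_\nu$. Let $\nu_*$ be the first scale with a single cluster. There are polynomially many sequences with given $\nu_*$, and each contributes at most
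$$
C\,2^{\epsilon E\nu_*}\prod_{\nu<\nu_*}2^{2F_\nu-E_\nu}.
$$

For (10), suppose there are $k\ge2$ clusters at scale $\nu$. Put $\chi=1$ if $u,v$ are separated and $\chi=0$ otherwise. Then $F_\nu=k-1-\chi$, while (a) gives $E_\nu\ge2k-\chi$. So $2F_\nu-E_\nu\le-2-\chi$, and the product is at most $C4^{-\nu_*}\langle u-v\rangle^{-1}$. Summing over $2^{\nu_*}\ge c\langle u-v\rangle$ proves (10).

For (11), expand the square and glue the two graphs along $S\cup\{u,v\}$. By (b), every nonempty set of unpinned vertices is left by at least four edges. If it meets $S$, each graph supplies two; otherwise one graph supplies four. Thus $E_\nu\ge2F_\nu$. Since $2^{\nu_*}\le L$, (11) follows.

On $\mathbb Z^2$ we define $\Sigma_j[g]=\sum_X\Sigma_j^X$. Because the graphs are connected, an extra factor $e^{-\mu|a-b|}$ in the bound on $g$ gives a factor $e^{-\mu|u-v|}$ in (10). The bounds hold for complex $g$, and $\Sigma_j$ is holomorphic in $g$. By Cauchy's estimate, for small $\lambda$,
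$$
|g'_{ab}-g_{ab}|\le\lambda\langle a-b\rangle^{-1+\epsilon}
\quad\Longrightarrow\quad
|(\Sigma_j[g']-\Sigma_j[g])_{uv}|\le C\lambda\langle u-v\rangle^{-3+\delta}. \tag{12}
$$

## 5. The pure case (lattice)

For translation-invariant matrices write $g_{uv}=g(u-v)$ and $\hat g(k)=\sum_rg(r)e^{-ik\cdot r}$. From (5),
$$
\det\hat D(k)=(s^2-2s-1)^2+2s(s^2-1)(2-\cos k_1-\cos k_2). \tag{13}
$$
The eigenvectors of $\rho$ are $|l\rangle=\frac12(e^{i\pi la/4})_{a=0}^3$, $l=\pm1,\pm3$, and their eigenvalues are distinct. Put $s=s_0+m$, with $|m|$ small. Then $\hat D(0)=V-s\rho^2$ equals $\mp im$ on $|\pm1\rangle$ and $\pm i(s+s_0^{-1})$ on $|\pm3\rangle$.

Let $g_0=g_0^m$ have Fourier transform $\hat D^{-1}$. Uniformly in $m$, including $m=0$,
$$
|g_0(r)|+\langle r\rangle\,|g_0(r+\mathsf e_a)-g_0(r)|\le C\langle r\rangle^{-1}e^{-c_0|m||r|},
$$
$$
\sup_r|g_0^m(r)-g_0^0(r)|\le C|m|^{1/2},\qquad \Delta_Y(g_0)\ge2^{-8|Y|-2}. \tag{14}
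$$

To prove the first line, note that the adjugate of $\hat D$ is a trigonometric polynomial. It vanishes at $m=k=0$, where $\hat D$ has rank two. So $|\hat g_0|\le C/(|m|+|k|)$, which suffices for bounded $r$. For large $r$ with, say, $|r_1|\ge|r_2|$, integrate over $k_1$ by residues. The pole lies at $k_1=\pm i\lambda$, with $\lambda\asymp|m|+|k_2|$. There the adjugate is $O(\lambda)$, and the derivative of (13) has size $\lambda$. Hence $|g_0(r)|\le C\int e^{-\lambda|r_1|}dk_2$. A lattice difference adds a factor $O(\lambda)$.

The resolvent identity gives $|\hat g_0^m-\hat g_0^0|\le C|m|^{1/2}|k|^{-3/2}$, which proves the second bound.

For the last bound, take $m\ne0$ and put vacancies on $Y$. For each of the four twists, $\det D_y^\theta/\det D^\theta\to\Delta_Y(g_0)$ as $L\to\infty$. The sum of the four determinants (6) is $4\sum_hQ_h^2$, which lies between $Q^2$ and $4Q^2$. Also $Q\{y\}/Q\{1\}\ge2^{-4|Y|}$, since this ratio is the pure average of $\prod(1+\sigma_u\sigma_v/s)^{-1}$ over the edges meeting $Y$. The bound follows, and extends to $m=0$ by continuity.

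## 6. Mass renormalization

We solve the Dyson equation $(V-sK-\Sigma[g])\,g=1$ in formal series
$$
g=\sum_{j\ge0}x^jg_j,\qquad s=s_0+m+\sum_{j\ge1}x^js_j(m).
$$
In this section $D=V-(s_0+m)K$. Let $\Pi_j$ be the coefficient of $x^j$ in $\sum_ix^i\Sigma_i[g]$. It depends only on $g_0,\dots,g_{j-1}$. Define recursively
$$
s_j(m)=i\langle1|\hat\Pi_j(0)|1\rangle,\qquad B_j=\Pi_j+s_j(m)K,\qquad g_j=\sum_{l=1}^j(g_0B_l)\,g_{j-l}. \tag{15}
$$
Then $Dg_j=\sum_lB_lg_{j-l}$, which is the Dyson equation at order $j$. The coefficients in (1) will be $s_j=s_j(0)$.

We show by induction that $s_j(m)$ is real and bounded, and that for every $\epsilon>0$ and some $\vartheta_j\in(0,1]$,
$$
|g_j(r)|\le C_{j,\epsilon}\langle r\rangle^{-1+\epsilon}e^{-c_0|m||r|}, \tag{16}
$$
$$
|s_j(m)-s_j(0)|+\sup_r|g_j^m(r)-g_j^0(r)|\le C_j|m|^{\vartheta_j}. \tag{17}
$$
The induction also carries the symmetries of $g_0$: each $g_j$ is real and antisymmetric, and $g_j(\mathsf Rr)=\rho^{-1}g_j(r)\rho$ for the quarter turn $\mathsf R$.

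Assume all this below order $j$. By (14), the kernel $\sum_{l<j}z^lg_l$ satisfies the hypotheses of (10) in a complex disc of $z$ that is independent of $m$. Cauchy's formula gives
$$
|\Pi_j(r)|\le C\langle r\rangle^{-3+\epsilon}e^{-c_0|m||r|}
$$
for every $\epsilon>0$. The kernel $\Pi_j$ inherits the symmetries, because $V$ commutes with $\rho$ and the coefficients in (9) are invariant under reversal of words. Thus $s_j(m)$ is real and bounded, and $\hat B_j(0)$ is diagonal in the basis $|l\rangle$.

By (15) and reality, $\hat B_j(0)$ vanishes on $|\pm1\rangle$. Therefore $\hat B_j(0)=\hat D(0)U_j$ with a constant matrix $U_j$ bounded uniformly in $m$. The kernel $B_j'=B_j-DU_j$ has zero sum and obeys the same bound as $\Pi_j$. So
$$
(g_0B_j)(r)=U_j\delta_{r,0}+\sum_z\,[g_0(r-z)-g_0(r)]\,B_j'(z).
$$
Use the gradient bound in (14) for $|z|\le|r|/2$, and the bound on $g_0$ for the other $z$. This gives
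$$
|(g_0B_j)(r)|\le C\langle r\rangle^{-2+\epsilon}e^{-c_0|m||r|}. \tag{18}
$$
The convolution of $\langle r\rangle^{-2+\epsilon}$ with $\langle r\rangle^{-1+\epsilon}$ is $O(\langle r\rangle^{-1+2\epsilon})$. This proves (16).

For (17), interpolate between (16) and the uniform bounds on $g_l^m-g_l^0$, $l<j$. For any fixed $\epsilon$ this gives $|g_l^m(r)-g_l^0(r)|\le C|m|^\vartheta\langle r\rangle^{-1+\epsilon}$ with some $\vartheta>0$. By (12) and Cauchy's formula, $|\Pi_j^m(r)-\Pi_j^0(r)|\le C|m|^\vartheta\langle r\rangle^{-5/2}$. This proves the claim for $s_j$. It also bounds the change of $g_0B_j$, uniformly in $r$, by a positive power of $|m|$. Interpolating with (18), that change is at most $C|m|^{\vartheta'}\langle r\rangle^{-3/2}$. The convolution in (15) then gives (17).

Finally, for $m\ne0$ all kernels are summable, and $g$ is the formal inverse of $D-\sum x^lB_l$. So $g_j$ has the required symmetries. They pass to $m=0$ by (17).

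## 7. Twisted determinants (torus)

Fix integers $d,n\ge1$ and a small density $\bar x$. Put
$$
m=\pm\bar x^{\,d},\qquad \ell=\lceil m^{-2}\rceil,\qquad L=4\ell .
$$
We study the model on the torus of side $L$ along the curve
$$
s(x)=s_0+m+\sum_{j=1}^nx^js_j(m),\qquad0\le x\le\bar x. \tag{19}
$$
Call a quantity *negligible* if it is $O(L^{c_1}\bar x^{\,c_2n})$, uniformly in $x$, with $c_1,c_2>0$ independent of $n$ and $d$. The implied constant may depend on $n$ and $d$. Only finitely many such bounds occur below. We take $n$ so large, given $d$, that all of them tend to zero with $\bar x$.

Let $g(r)=\sum_{j\le n}x^jg_j(r)$ for $|r|\le R=L/(10n+10)$, and $g(r)=0$ otherwise. From now on $\Sigma=\sum_{j\le n}x^j\Sigma_j[g]$ and $W=V_\omega-\Sigma$.

A set of at most $n$ sites on the torus splits into groups not coupled by $g$, each of diameter at most $L/10$. Its determinant $\Delta_Y$ factorizes accordingly. It is bounded below by (14), since $g-g_0$ is uniformly small. As the graphs are connected, $\Sigma$ has the same kernel on the torus as in the plane.

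The entries of
$$
\mathcal F=(V-s(x)K-\Sigma)\,g-1
$$
are negligible. Indeed, without the cutoff $R$ they are holomorphic and bounded in a fixed disc of $x$, by (10) and (16). Their Taylor coefficients vanish through order $n$, so they are $O(x^{n+1})$. By (12) and (16), the cutoff adds $O(e^{-c_0|m|R})$, which is smaller than any power of $\bar x$.

Now define
$$
\mathcal T'=\sum_{|S|+j\le n}x^j\xi_S\mathcal T_{S,j},\qquad G=g+g\mathcal T'g .
$$
The matrix $G$ is real and has range at most $L/10$. Multiplying out,
$$
D_yG=1+\mathcal E,\qquad \mathcal E=\mathcal F(1+\mathcal T'g)+\mathcal Rg,\qquad \mathcal R=\mathcal T'-W-Wg\mathcal T'. \tag{20}
$$

To estimate $\mathcal R$, hold $g$ fixed and give $x^j\xi_S$ the degree $j+|S|$. The identities $\omega_v=\xi_v+x$ and $\omega_v\xi_v=(1-x)(\xi_v+x)$ show that multiplication by $\omega_v$ never lowers the degree. They also show that it is bounded in the $\ell^2$ norm of the coefficients. By (7), $\mathcal R$ therefore contains only degrees $n+1,\dots,2n$. By (10) and (11), the coefficients of each entry have $\ell^2$ norm at most $CL^5$. The $\xi_S$ are orthogonal, with $\mathbb E\xi_S^2\le x^{|S|}$. Hence
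$$
\mathbb E|\mathcal R_{uv}|^2\le CL^{10}x^{n+1},\qquad \mathbb E|\mathcal T'_{uv}|^2\le CL .
$$

Let $\|\cdot\|$ be the sum of the absolute values of all entries. By the Cauchy–Schwarz and Markov inequalities, $\|\mathcal E\|$ and $\|G\|\,\|\mathcal E\|$ are negligible outside an event of negligible probability. Twisting (20), we find that $D_y^\theta$ is then invertible for all real $\theta$, with inverse negligibly different from $G^\theta$. Up to a negligible error,
$$
\partial_{\theta_a}\log\det D_y^\theta=\operatorname{Tr}\big(G^\theta\partial_{\theta_a}D_y^\theta\big)=\frac iL\sum_{u,v}(u-v)_a\operatorname{tr}\big[(D_y)_{uv}G_{vu}\big].
$$
The right side is purely imaginary, so $\log|\det D_y^\theta|$ varies negligibly with $\theta$. By (6), outside an event of negligible probability,
$$
\text{the four numbers }|1-2q_h|\text{ differ negligibly.} \tag{21}
$$

## 8. The critical line ($p\to1$)

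By (4), $q_h\le\frac12$ for $h\ne0$. Under (21), these three numbers have a common value $q$ with $|6q-1|=1-2q$, up to negligible errors. So $q$ is negligibly close to $0$ or $\frac14$. Put
$$
f(y)=\tfrac43(1-q_0)=\tfrac23\,\phi_y(|\Gamma|=2)+\phi_y(|\Gamma|=4).
$$
We have shown that $\mathbb E\min(f,1-f)$ is negligible.

Removing a site amounts to conditioning its four edges to be closed, an event of probability at least $e^{-8\beta}$. It therefore changes $f$ by at most $e^{8\beta}\min(f,1-f)$, evaluated before the removal. By the Efron–Stein inequality, $\operatorname{Var}f$ is negligible. So is
$$
\mathbb Ef\,(1-\mathbb Ef)=\mathbb E[f(1-f)]+\operatorname{Var}f .
$$
Since $\mathbb Ef$ is continuous along (19), it stays near $0$ throughout or near $1$ throughout.

The choice is made at $x=0$. There $2Q_0-Q$ is a polynomial in $1/s$ with constant term $1$. By (6) and (13), its only zero for $s>1$ is a simple zero at $s_0$. So $q_0-\frac12$ has the sign of $m$.

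For $m>0$ it follows that $\mathbb Ef$ is negligible. So is the averaged probability of an open cycle of nonzero class. For $m<0$, the event $\Gamma\ne\mathbb Z_2^2$ has negligible averaged probability. So does a dual-open cycle of nonzero class, because such a cycle would have to cross an open cycle when $\Gamma=\mathbb Z_2^2$.

We now pass to the plane, at $x=\bar x$, first for $m>0$. By Harris's inequality, the measure $\mathbb E\phi_y$ on the torus is positively associated. It also has all the lattice symmetries. Let $z\in\partial\Lambda_\ell$, say with $z_1=\ell$. Take the event $\{0\leftrightarrow z\text{ in }\Lambda_\ell\}$, its mirror image in the line $r_1=\ell$, and the translates of both by $(2\ell,0)$. Together these four events produce a closed walk winding once around the torus. Thus
$$
\big[\mathbb E\phi_y(0\leftrightarrow z\text{ in }\Lambda_\ell)\big]^4\le\mathbb E\phi_y(\Gamma\ne0).
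$$
By (3) and comparison with the free measure, $\zeta=\mathbb E\phi^1_{\Lambda_\ell}(0\leftrightarrow\partial\Lambda_\ell)$ is negligible. In particular, $24\ell\zeta\le\frac12$ for small $\bar x$.

Consider an open path in the plane from $z^{(0)}=0$ to distance $3\ell k$. Let $z^{(i+1)}$ be its last point at distance $3\ell$ from $z^{(i)}$. The points $z^{(0)},\dots,z^{(k-1)}$ are at mutual distance at least $3\ell$, and there are at most $(24\ell)^k$ possible sequences. Each point is connected to the boundary of its translate of $\Lambda_\ell$. Wiring these boxes can only increase this probability, and their disorder variables are independent. Hence
$$
\mathbb E\phi_y(0\leftrightarrow\partial\Lambda_{3\ell k})\le(24\ell\zeta)^k\le2^{-k}, \tag{22}
$$
and the magnetization vanishes.

For $m<0$ the same argument applies to the dual configuration. In a box of the torus it dominates the free dual measure, because the primal configuration is dominated by the wired one. So (22) holds for dual connections. By Borel–Cantelli, almost surely only finitely many dual circuits surround the origin. There is then an infinite open cluster, and by translation invariance the magnetization is positive.

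Writing $x$ for $\bar x$, we have proved that for every $d$, for $n$ large enough, and for all small $x$,
$$
s_0-x^d+\sum_{j=1}^nx^js_j(-x^d)\ \le\ \coth\beta_c\ \le\ s_0+x^d+\sum_{j=1}^nx^js_j(x^d). \tag{23}
$$
Given $N$, choose $d\ge(N+1)/\min_{j\le N}\vartheta_j$, and then $n\ge N$ large. By (17), we may replace $s_j(\pm x^d)$ by $s_j(0)$ for $j\le N$, with error $O(x^{N+1})$. The terms with $j>N$ are also $O(x^{N+1})$. This completes the proof of (1).

## 9. Slope and curvature

We evaluate (15) at $m=0$. Introduce
$$
\alpha=\frac12\Big(1+\frac{\sqrt2}\pi\Big),\qquad\gamma=\frac12\Big(s_0-\frac{\sqrt2}\pi\Big),
$$
and the potential kernel of the square lattice,
$$
\mathsf a(r)=\int\frac{d^2k}{(2\pi)^2}\,\frac{1-\cos k\cdot r}{1-\frac12(\cos k_1+\cos k_2)},\qquad \mathsf a(1,0)=1,\quad \mathsf a(1,1)=\frac4\pi .
$$
Let $C_j$ and $\nabla_j$ be the half-sum and half-difference of the forward and backward shifts along axis $j$.

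With $b_j=1-s_0e^{ik_j}$, the first row of the adjugate of $\hat D$ is
$$
\big(b_2-\bar b_2,\ \ b_1\bar b_2-2,\ \ b_2+\bar b_2-b_1|b_2|^2,\ \ b_1b_2-2\big).
$$
The other rows follow by rotation. Pass to the basis $|1\rangle,|3\rangle,|-3\rangle,|-1\rangle$, and put
$$
\eta=-i\rho^2=\mathrm{diag}(1,-1,1,-1),\qquad Z=\mathrm{diag}(s_0^{-1},s_0,s_0,s_0^{-1})^{1/2},\qquad\Omega=\mathrm{diag}(\alpha,\gamma,-\gamma,-\alpha).
$$
Dividing by (13) and inverting the Fourier transform gives
$$
\tau:=(V^{-1}-g_0(0))^{-1}=i(Z\Omega Z)^{-1},\qquad g_0(r)\,\eta=iZM(r)Z\quad(r\ne0).
$$
Here $M(r)$ is the Hermitian Toeplitz matrix with first column
$$
-\frac18\begin{pmatrix}\sqrt2\,(1-C_1C_2)\\ (1-C_2)\nabla_1-i(1-C_1)\nabla_2\\ \sqrt2\,(C_1-C_2+i\nabla_1\nabla_2)\\ (3+C_2)\nabla_1+i(3+C_1)\nabla_2\end{pmatrix}\mathsf a(r). \tag{24}
$$

At first order, (7) gives $\Pi_1(r)=\tau\delta_{r,0}$. With $b_c=\frac12\ln s_0$, we obtain
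$$
s_1=-\frac{s_0}\alpha,\qquad\frac1{T_c}\frac{dT_c}{dp}\Big|_{p=1}=\frac1{b_c\,(1+\sqrt2/\pi)} . \tag{25}
$$
This is the slope predicted in [1, 3].

At second order, $\Pi_2=\Sigma_2[g_0]+\tau g_1(0)\tau\,\delta_{r,0}$. Equation (7) on a single site gives $\Sigma_2^{\{0\}}=-\tau^3V^{-1}g_0(0)$. Since $K=(V-D)/s_0$, the recursion gives
$$
g_1=g_0\,(\tau-V/\alpha)\,g_0+g_0/\alpha .
$$
On $|1\rangle$ we have $\tau V^{-1}=1/\alpha$, so the contribution of $g_0/\alpha$ cancels that of $\Sigma_2^{\{0\}}$.

The matrix $\tau-V/\alpha$ vanishes on $|\pm1\rangle$ and equals $\pm i(\gamma^{-1}-\alpha^{-1})/s_0$ on $|\pm3\rangle$. Its contribution to $s_2$ is $s_0\alpha^{-2}(\alpha^{-1}-\gamma^{-1})I$, where
$$
I=\int\frac{d^2k}{(2\pi)^2}\Big(|\langle3|\hat g_0|1\rangle|^2-|\langle-3|\hat g_0|1\rangle|^2\Big)=\int\frac{d^2k}{(2\pi)^2}\,\frac{3U-2U^2-1}8 ,
$$
with $U=(1-\cos k_1)(1-\cos k_2)/(2-\cos k_1-\cos k_2)$. Use $\int\frac{dk}{2\pi}(b+1-\cos k)^{-1}=(b^2+2b)^{-1/2}$ and its derivative in $b$. The averages of $U$ and $U^2$ are then $1-2/\pi$ and $3/2-4/\pi$, so $I=-(1-2/\pi)/8$.

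There remain the pairs $X=\{0,r\}$. At order $x^2$ the partition in (9) has one part for each site. It has no proper closed interval exactly when the word changes site at least three times. Each run at one site sums to $\tau$. Since $g_0(-r)=\eta g_0(r)\eta$, the words with $k$ changes contribute
$$
i\langle1|(\tau g_0(r)\eta)^k\tau|1\rangle=-s_0\big[(-\Omega^{-1}M)^k\Omega^{-1}\big]_{11}.
$$
Summing over $k\ge3$ as a rational function, we arrive at
$$
s_2=-s_0\Big[\frac{1-2/\pi}{8\alpha^2}\Big(\frac1\alpha-\frac1\gamma\Big)+\sum_{r\ne0}\varphi(r)\Big],
$$
$$
\varphi(r)=-\Big[\big(\Omega^{-1}M(r)\big)^3\big(\Omega+M(r)\big)^{-1}\Big]_{11}. \tag{26}
$$
The inverse exists because $\Delta_{\{0,r\}}(g_0)>0$. The sum converges absolutely because $M(r)=O(1/|r|)$. In terms of the inverse temperature,
$$
\beta_c=b_c+\frac x{2\alpha}+\Big(\frac{s_0}{4\alpha^2}-\frac{s_2}{2s_0}\Big)x^2+O(x^3). \tag{27}
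$$

Formulas (25)–(27) are exact. The decimals that follow were evaluated by hand and are not part of the proof.

| $r$ | (1,0) | (1,1) | (2,0) | (2,1) | (2,2) | (3,0) | (3,1) | (3,2) | (3,3) |
|---|---|---|---|---|---|---|---|---|---|
| $10^5\varphi$ | 5554 | 789 | 490 | 174 | 66 | 84 | 51 | 27 | 14 |

With their symmetric images, these terms sum to $0.3001$. Replacing the remaining terms by their leading behaviour $\alpha^{-5}\pi^{-4}(r_1^2+r_2^2)^{-2}$ adds $0.0105$. Thus $s_1\approx-3.3296$, $s_2\approx-0.825$, and
$$
T_c(p)/T_c(1)\approx1-1.5648\,x-0.544\,x^2 .
$$

The published data of [5] give an independent check. They list $\coth\beta_c=2.073866$ at $x=0.1$ and $2.24578$ at $x=0.05$. The quotient $(\coth\beta_c-s_0-s_1x)/x^2$ is $-0.739$ and $-0.782$ at these points. Linear extrapolation to $x=0$ gives about $-0.825$.

## 10. Concluding discussion

We have located the critical line of the site-diluted 2D Ising model to every power of the vacancy density. The first-order condition of vanishing mass in [3] is thereby proved and extended to all orders, and the curvature is given by (26).

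The absence of logarithms has a simple origin. When the self-energy is expressed through the averaged propagator, at least three lines cross any cut between its endpoints. It then decays almost as $|r|^{-3}$, and its value at zero momentum is finite at each order. The marginal disorder weakens the bound (16) on the propagator only by an arbitrarily small power, which does not spoil this convergence.

By (22) and monotonicity, the proof also gives exponential decay of averaged spin correlations for $\beta\le\beta_c-x^N$, for any fixed $N$ and small $x$. We do not claim that the series (1) converges. Nor does the argument reach the exponentially narrow interval around $T_c$ in which the double-logarithmic specific heat of [3, 4] is expected. That interval would require control of the constants as the order grows.
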